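\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\Lam{\Lambda}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}

\begin{document}
\title{Free volume, close packing, and the Salsburg--Wood law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \textit{free volume law} predicts that the pressure of hard spheres in $\R^d$ diverges like $d\rho/(1-\rho/\rho_*)$ as the number density $\rho$ approaches its maximum $\rho_*$. Salsburg and Wood derived this in 1962 for a fixed number of spheres. We prove it in the thermodynamic limit in dimensions $2$, $3$, $8$ and $24$, the dimensions $d\ge2$ in which $\rho_*$ is known.

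The law follows from an expansion of the entropy up to an additive $o(1)$. We insert the spheres in stages and bound the room left by those already placed, using a comparison with a crystal.
\end{abstract}

\maketitle

\section{Introduction}

How much room does a sphere have in a packing that is almost as dense as possible? In a crystal stretched by a factor $1+\delta$, each sphere can rattle in a cell of width $\delta$. This suggests a volume of order $\delta^d$, and one half of the suggestion is elementary.

Our spheres have diameter $1$, and $v_*$ is the least possible volume per sphere in a packing of $\R^d$. Place $n$ centers in a cubic torus $\mathcal T$ of volume $V$, and let $E_n$ be the event that their pairwise distances are at least $1$. The partition function and the entropy are
\[ Z(n,V)=\frac1{n!}\int_{\mathcal T^n}\mathbf 1_{E_n}\,dx_1\cdots dx_n, \qquad s(v)=\lim_{n\to\infty,\ V/n\to v}\frac1n\log Z(n,V)\,. \]
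For $v>v_*$ the limit exists and is increasing and concave in $v$ \cite[Chapter 3]{ruelle}. We always write $v=v_*(1+\delta)^d$.

\begin{prop}[The cell bound]
\label{prop:cell}
In every dimension, $s(v)\ge d\log\delta+\log\vol B(0,1/2)$.
\end{prop}

\begin{proof}
Stretch a densest packing by $1+\delta'$, where $\delta'<\delta$. For large $n$, we can fit $n$ of its spheres into the torus. Moving each center by at most $\delta'/2$ leaves a packing, so $Z(n,V)\ge(\vol B(0,\delta'/2))^n$. Now let $\delta'\to\delta$.
\end{proof}

We are interested in the other half. Perkins \cite{perkins} obtained upper bounds on $Z$ by writing
\[ \Pr[E_n]=\prod_{k<n}\E[\,\text{fraction of $\mathcal T$ available to the next center}\mid E_k\,] \]
and comparing each factor with its value in a simpler environment. At low density that environment consists of independent centers. The comparison is his repulsion inequality, and the resulting bound is his birthday inequality. He also showed, using the cell bound around the Leech lattice, that the birthday inequality fails at high density in dimension $24$.

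We seek upper bounds at the opposite end of the density range. We insert the spheres one large cube at a time, and bound the volume available to each cube given the earlier ones. Our comparison, which loosely resembles the repulsion inequality, is Lemma \ref{lem:average}: on a logarithmic scale, a block of spheres has no more room in a random environment than in the average environment. After symmetrization the average environment is a crystal. We conclude that in dimensions $2$, $3$, $8$ and $24$ the cell bound is sharp up to an additive term that converges to a constant.

\section{Hard spheres}
\label{sec:spheres}

Let $\alpha$ be the packing density and $\alpha_*$ its maximum, so that $\alpha/\alpha_*=v_*/v$. The free energy studied in \cite{perkins} is $F_d(\alpha)=-\lim\frac1n\log\Pr[E_n]=1+\log v-s(v)$.

\begin{defn}
The pressure $p(v)$, in units of the temperature, is any number between the two one-sided derivatives of $s$ at $v$. The free volume law holds if
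\[ p(v)\,v=\frac{d+o(1)}{1-\alpha/\alpha_*}\qquad\text{as }\alpha\to\alpha_*\,. \]
\end{defn}

For $d=1$ the law is an identity \cite{tonks}. For $d=2,3$ it is the prediction of cell theory, and it agrees with simulations \cite{ahy}. Salsburg and Wood \cite{sw} derived it for a fixed number of spheres near a stable close packing, where the configuration space shrinks to a polytope; see also \cite{ss}. Their argument takes $\delta\to0$ before $n\to\infty$. In the correct order of limits there is spare volume of order $\delta n$, enough for vacancies, dislocations and grain boundaries, and there is no global reference crystal. Fisher \cite{fisher} used convexity to turn bounds on the free energy into bounds on the pressure near close packing, but these do not give the law. Recent rigorous work concerns the fluid phase \cite{gobel} or hyperbolic space \cite{bmp}. As far as we know, the law has not been proved in any dimension $d\ge2$.

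\begin{theorem}
\label{thm:main}
For $d\in\{2,3,8,24\}$ there is a real constant $\sigma_d$ such that
\[ s(v)=d\log\delta+\sigma_d+o(1)\qquad\text{as }\delta\to0\,. \]
Equivalently, $F_d(\alpha)+d\log(1-\alpha/\alpha_*)$ has a finite limit as $\alpha\to\alpha_*$.
\end{theorem}

\begin{cor}
\label{cor:law}
The free volume law holds in dimensions $2$, $3$, $8$ and $24$.
\end{cor}

\begin{proof}
Put $y=v-v_*\sim dv_*\delta$. For fixed $\lambda>1$, concavity and Theorem \ref{thm:main} give
\[ \frac{d\log\lambda+o(1)}{\lambda-1}\le y\,p(v)\le\frac{d\log\lambda+o(1)}{1-1/\lambda}\,. \]
Letting $\lambda\to1$ shows that $y\,p(v)\to d$. Finally $y/v=1-\alpha/\alpha_*$.
\end{proof}

Note that an error of $O(1)$ in Theorem \ref{thm:main} would give only the order of the pressure.

From now on $d\in\{2,3,8,24\}$, and $C$ denotes constants depending only on $d$. A \textit{close packing} is an isometric copy, with minimum distance $1$, of the hexagonal lattice, of any close-packed stacking of hexagonal layers in $\R^3$, of $E_8$, or of the Leech lattice. An \textit{edge} of a close packing $\Lam$ is a pair of points at distance $1$; all other distances are at least $\sqrt{3/2}$. Each point has $\tau=6$, $12$, $240$ or $196560$ neighbors, and the vectors to its neighbors sum to zero.

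The \textit{strain} of a displacement $u:\Lam\to\R^d$ on an edge $e=\{x,y\}$ is $D_eu=\langle u(x)-u(y),x-y\rangle$. It satisfies
\begin{equation}
\label{eq:linear}
1+D_eu\le|x+u(x)-y-u(y)|\le1+D_eu+\tfrac12|u(x)-u(y)|^2\,.
\end{equation}
For a cube $Q$ of side $L$, put $m=L^d/v_*$, and let $Q[r]$ be the set of points at distance at least $r$ from the complement of $Q$.

\begin{defn}
\label{def:K}
Let $\Lam$ be a close packing, and let $S\subset\Lam$ contain $\Lam\cap Q[1]$ and lie within distance $1$ of $Q$. The polytope $K(\Lam,Q,S)$ consists of all $u:S\to\R^d$ with
\[ \|u\|_\infty\le L^{d+7},\qquad D_eu\ge0\ \text{ for all edges }e\subset Q[1],\qquad\sum_{e\subset Q[1]}D_eu\le\frac{\tau m}2+L^{d-1/2}\,. \]
Let $b_L$ be the supremum of $m^{-1}\log\vol K(\Lam,Q,S)$ over all such $\Lam$, $Q$ and $S$.
\end{defn}

The first condition makes $b_L$ finite. Set $\sigma=\liminf_{\delta\to0}(s(v)-d\log\delta)$. We will prove two estimates.

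\begin{prop}
\label{prop:upper}
As $L\to\infty$, we have $\limsup_{\delta\to0}\,(s(v)-d\log\delta)\le b_L+o(1)$.
\end{prop}

\begin{prop}
\label{prop:polytope}
If $\sigma$ is finite, then $\limsup_{L\to\infty}b_L\le\sigma$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:cell} gives $\sigma>-\infty$, and Proposition \ref{prop:upper} for a single large $L$ gives $\sigma<\infty$. Propositions \ref{prop:upper} and \ref{prop:polytope} then show that the upper limit of $s(v)-d\log\delta$ is at most its lower limit.
\end{proof}

\section{Close packings}
\label{sec:close}

In this section we show that close packings are rigid, and that nearly optimal packings resemble them almost everywhere. An \textit{infinitesimal motion} is a map $x\mapsto Ax+b$ with $A$ antisymmetric.

\begin{lemma}
\label{lem:rigid}
There is a constant $R_0\ge5$ with the following property. For each close packing $\Lam$, each $z\in\Lam$ and each $u:\Lam\cap B(z,R_0)\to\R^d$, some infinitesimal motion $r$ satisfies
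\[ \max|u-r|\le C\sum_{e\subset B(z,R_0)}|D_eu|\,. \]
\end{lemma}

\begin{proof}
The set $\Lam\cap B(z,R_0)$ has finitely many possible shapes. By linear algebra it suffices to show that $u$ is an infinitesimal motion when all its strains vanish.

We first show that $u$ is an infinitesimal motion on the \textit{star} of $x$, meaning $x$ and its neighbors, if the strains vanish within a bounded distance of $x$. For $d=2$, the edges form a tiling by triangles. For $d=3$, they form a face-to-face tiling by regular tetrahedra and octahedra. These tiles are infinitesimally rigid, and the claim follows.

For $d=8,24$ we use embedded sublattices, an idea also found in \cite{cjkt}. Let $M$ be the set of minimal vectors and $N(e)=\{f\in M:\langle e,f\rangle=1/2\}$. We need these facts \cite{dgs}, \cite[Chapter 14]{cs}. The set $M$ is a tight spherical design of strength $7$ or $11$ respectively. In their own subspheres, $N(e)$ is a design of strength $5$ or $7$, and $N(e)\cap N(f)$ has strength at least $2$ for $f\in N(e)$.

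Put $\phi(e)=u(x+e)-u(x)$. If $f\in N(e)$ and $g\in N(e)\cap N(f)$, then $e,f,g$ generate a face-centered cubic lattice. By the case $d=3$, the projection of $u$ to their span is affine near $x$ on the coset of this lattice through $x$. As $g$ varies these spans fill out $\R^d$, so
\[ \phi(-e)=-\phi(e),\qquad\phi(e)=\phi(f)+\phi(e-f)\,. \]
Since $f\mapsto e-f$ permutes $N(e)$, the average of $\phi$ over $N(e)$ is $\phi(e)/2$. By tightness, the odd functions on $M$ are the restrictions of the harmonic polynomials of degrees $1,3$ for $d=8$, and $1,3,5$ for $d=24$. Averaging over $N(e)$ multiplies these by the normalized Gegenbauer values at $1/2$, which are
\[ \tfrac12,\ -\tfrac1{28}\quad(d=8),\qquad\tfrac12,\ \tfrac7{92},\ -\tfrac1{460}\quad(d=24). \]
Hence $\phi$ is linear. No nonzero quadratic form vanishes on a $4$-design, so $\langle\phi(e),e\rangle=0$ forces $\phi$ to be antisymmetric. This proves the claim about stars.

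Next, for any $\nu\ne0$, the neighbor vectors $e$ of a point with $\langle e,\nu\rangle>0$ span $\R^d$. For $d\ne3$, if they were all orthogonal to some $\nu'\neq0$, the form $\langle e,\nu\rangle\langle e,\nu'\rangle$ would vanish on the minimal vectors, which form a $4$-design. For $d=3$ with horizontal layers, the claim is clear if $\nu$ is vertical. Otherwise two independent horizontal vectors qualify, and so does one of the six others, since those span $\R^3$ and sum to zero. By compactness there is $\rho_0$ such that each point at distance at least $\rho_0$ from $z$ has $d$ neighbors, in independent directions, that are closer to $z$ by a fixed amount.

Adjacent stars share $d+1$ affinely independent points. So for large $R_0$, the map $u$ is a single infinitesimal motion on $B(z,\rho_0)$. The previous paragraph extends this to the remaining points in order of distance from $z$.
\end{proof}

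\begin{defn}
Let $\eta\le1/20$. A packing $X$ is $(R,\eta)$-regular at $z$ if there is a close packing $\Lam$ such that each point of $X\cap B(z,R)$ is within $\eta$ of $\Lam$, and each $x\in\Lam\cap B(z,R)$ is within $\eta$ of a point $\hat x\in X$, its partner. An $\eta$-bond is a pair $x,y\in X$ with $|x-y|\le1+2\eta$ such that $X$ is $(10,\eta)$-regular at both $x$ and $y$. Its gap is $|x-y|-1$.
\end{defn}

\begin{lemma}
\label{lem:fit}
Let $\eta$ be small and $R$ large. Suppose $X$ is $(R,\eta)$-regular at $z$, and let $\Gamma$ be the total gap of the $\eta$-bonds in $B(z,R/2)$. Then some isometry $g$ satisfies $|\hat x-g(x)|\le CR^2\Gamma$ for all $x\in\Lam\cap B(z,R/3)$.
\end{lemma}

\begin{proof}
For such an $x$, choose an isometry $g_x$ minimizing $\mu=\max|u|$, where $u(y)=g_x^{-1}(\hat y)-y$ on $\Lam\cap B(x,R_0)$. Then $\mu\le\eta$. By \eqref{eq:linear} and Lemma \ref{lem:rigid}, $u$ is within $C(\Gamma+\mu^2)$ of an infinitesimal motion of size $O(\mu)$. This in turn is within $O(\mu^2)$ of the displacement of an isometry. Minimality gives $\mu\le C(\Gamma+\mu^2)$, and so $\mu\le C\Gamma$.

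For adjacent $x,x'$, the isometries $g_x$ and $g_{x'}$ therefore differ by $O(\Gamma)$ on the star of $x$, and by $O(R\Gamma)$ on $B(z,R)$. Sum this along paths of length $O(R)$ from a point near $z$.
\end{proof}

The \textit{excess} of a packing of $n$ spheres in a large torus is $\mathcal E=V-nv_*$. The next lemma is where the solutions of the packing problem enter. For other stability results in dimensions $8$ and $24$, see \cite{brr}. We need both the linear dependence on $\mathcal E$ in (a) and the exact constant in (b).

\begin{lemma}
\label{lem:stable}
Let $X$ be a packing of the torus with excess $\mathcal E$.
\begin{enumerate}
\item[(a)] The points at which $X$ is not $(R,\eta)$-regular have volume at most $C_{R,\eta}\,\mathcal E$.
\item[(b)] For small $\eta$, the total gap of all $\eta$-bonds is at most $(1+C\eta)\,\tau\mathcal E/(2dv_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof for $d=2,3$]
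Add centers until $X$ is saturated. This decreases the excess, adds at most $\mathcal E/v_*$ centers, and adds none within distance $8$ of a bond. So we may assume that $X$ is saturated.

In both dimensions there is a score $q(x)\ge0$ with $\sum_{x\in X}q(x)\le\mathcal E$. For $d=2$, it is the area of the Voronoi cell minus $v_*$, and it vanishes only for the regular hexagon circumscribed about the disk \cite{ft}. For $d=3$, it is given by Hales \cite[Section 1.2]{hales05}, as the Voronoi volume minus $v_*$ plus a negligible correction. It is a continuous function on the compact space of decomposition stars. It vanishes only if the centers within $1.255$ of $x$ form the kissing arrangement of the face-centered cubic or the hexagonal close packing. A packing with such an arrangement around every center is a close packing \cite[Section 1.3]{hales12}.

By compactness there are $R'$ and $c>0$, depending on $R$ and $\eta$, such that $X$ is $(R,\eta)$-regular at $z$ whenever $q\le c$ throughout $X\cap B(z,R')$. At most $\mathcal E/c$ centers have $q>c$, which proves (a).

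For (b) with $d=2$, the Voronoi cell at an end of a bond is a nearly regular hexagon. Push its sides inward until they touch the disk. Moving one side by half the corresponding gap $\gamma$ removes area $(1/\sqrt3+O(\eta))\gamma/2$, and the final hexagon still has area at least $v_*$. Each bond has two ends, and $1/\sqrt3=2dv_*/\tau$.

For (b) with $d=3$, we use the second form of Hales's proof \cite[Sections 6.3--6.4 and Chapter 8]{hales12}, \cite{flyspeck}, rescaled to diameter $1$. Space is partitioned, up to null sets, into Marchal cells, each cut out of the Rogers simplices belonging to a single Voronoi vertex. Put $\psi(h)=\max\{0,(1.26-h)/0.26\}$. For a cell $P$ define
\[ \chi(P)=\vol P-\frac{m_1}{4\pi}\operatorname{sol}(P)+\frac{m_2}\pi\sum_e\operatorname{dih}(P,e)\,\psi(|e|)\,. \]
Here $\operatorname{sol}(P)$ is the total solid angle of $P$ at centers, $e$ runs over the edges of $P$ joining two centers, and $m_1,m_2>0$ are constants with $m_1-12m_2=v_*$. An edge is \textit{critical} if its length lies in a certain subinterval of $[1.23,1.33]$. Hales proves three inequalities:
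\begin{itemize}
\item $\chi(P)\ge0$ if $P$ has no critical edge;
\item the sum of $\chi$ over all cells with a critical edge is nonnegative (this is the sum of his cell cluster inequalities);
\item $\sum_{y\ne x}\psi(|x-y|)\le12$ for every center $x$.
\end{itemize}
Summing the angles around centers and edges gives
\begin{equation}
\label{eq:marchal}
\mathcal E=\sum_P\chi(P)+m_2\sum_x\Big(12-\sum_{y\ne x}\psi(|x-y|)\Big)\,.
\end{equation}

Near a bond, the centers span a tiling by nearly regular tetrahedra and octahedra. Each Voronoi vertex there is close to the middle of one of these polyhedra, and its Rogers simplices lie in that polyhedron. So each polyhedron $P$ is a union of cells. Their edges have lengths close to $1$ or $\sqrt2$, so none is critical, and $\psi$ vanishes on the longer ones. Hence the values of $\chi$ on these cells add up to $\chi(P)\ge0$, defined by the same formula.

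Now $\chi(P)$ is a smooth function of the edge lengths of $P$. It vanishes when $P$ is regular with unit edges, by \eqref{eq:marchal} for the face-centered cubic lattice. By symmetry it equals $c_{\rm tet}+O(\eta)$ or $c_{\rm oct}+O(\eta)$ times the sum of the gaps along its edges. Similarly, the term of \eqref{eq:marchal} at an end of a bond is a constant $c_0$ times the sum of its twelve gaps.

Each bond has two ends, and lies in two tetrahedra and two octahedra. We may drop all other terms from \eqref{eq:marchal}, since their sum is nonnegative. Thus $\mathcal E$ is at least $2(c_0+c_{\rm tet}+c_{\rm oct})-C\eta$ times the total gap of the bonds. Applying the identity \eqref{eq:marchal} to a slightly stretched face-centered cubic lattice shows that $2(c_0+c_{\rm tet}+c_{\rm oct})=2dv_*/\tau$.
\end{proof}

\begin{proof}[Proof for $d=8,24$]
Rescale so that $v_*=1$. The diameter becomes $r_0=\sqrt2$ or $2$, and the optimal lattice $\Lam$ is even and unimodular. By \cite{viazovska,ckmrv} there is a radial Schwartz function $f$ with $f(0)=\hat f(0)=1$ and $\hat f\ge0$, such that on $|x|\ge r_0$ we have $f(x)\le0$, with equality exactly when $|x|^2\in2\Z$. Poisson summation gives
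\begin{equation}
\label{eq:poisson}
\sum_{x\ne y}|f(x-y)|+\frac1V\sum_{\xi\ne0}\hat f(\xi)\Big|\sum_{x}e^{2\pi i\langle\xi,x\rangle}\Big|^2=n-\frac{n^2}V\le\mathcal E\,.
\end{equation}
Here $x$ runs over one period of $X$, $y$ over its periodic extension, and $\xi$ over the frequencies of the torus.

Differentiate the identity $\sum_{x\in\Lam}f(tx)=t^{-d}\sum_{x\in\Lam}\hat f(x/t)$ at $t=1$. By the sign conditions, $\hat f$ vanishes to second order at all nonzero lattice vectors, and so does $f$ at all but the minimal ones. Hence $\tau r_0f'(r_0)=-d$. A bond of length $r_0(1+\gamma)$ therefore contributes $(2d/\tau+O(\eta))\gamma$ to \eqref{eq:poisson}, which proves (b).

For (a), choose a Schwartz function $\varphi\ge0$ with $\varphi(0)>0$ and $\int\varphi=1$, whose Fourier transform is supported in a ball of radius less than $1$ on which $\hat f\ge1/2$. Put $\varphi_X(z)=\sum_y\varphi(z-y)$. By \eqref{eq:poisson} and Parseval's identity, $\int_{\mathcal T}(\varphi_X-1)^2\le C\mathcal E$. By Markov's inequality, it is then enough to find $R'$ and $c>0$ such that $X$ is $(R,\eta)$-regular at $z$ whenever
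\[ \sum_{x\ne y\in X\cap B(z,R')}|f(x-y)|+\int_{B(z,R')}(\varphi_X-1)^2\le c\,. \]
By compactness, it suffices to show that a packing $Y$ of $\R^d$ with $\varphi_Y\equiv1$ and all squared distances in $2\Z$ is a close packing.

We argue as in \cite[Section 8]{ce}. The packing $Y$ has density $1$, and we may assume $0\in Y$. Then $Y$ generates an even lattice $\Lam'$ of full rank. Its covolume is at least $1$ by integrality, and at most $1$ because it contains $Y$. If $d=24$, then $\Lam'$ has no vector of squared length $2$, since otherwise $Y$ would have density at most $1/2$. So $\Lam'$ is $E_8$ or the Leech lattice \cite{cs}. Poisson summation gives $\varphi_{\Lam'}\equiv1\equiv\varphi_Y$. Since $\varphi\ge0$ and $\varphi(0)>0$, we have $Y=\Lam'$.
\end{proof}

\section{Free volume}
\label{sec:free}

In this section we insert the spheres one cube at a time. Each cube is anchored to the one before it. Without this, the unknown position of its crystal would cost a multiple of $\log(1/\delta)$.

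\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix a large $L$, put $R=10dL$, and choose $\eta\le1/L$ sufficiently small in terms of $L$. We let $n\to\infty$ and then $\delta\to0$. Take tori whose side is a multiple of $L$, and divide them into $k=V/L^d$ cubes, ordered lexicographically. For large $n$ we have $\mathcal E\le d\delta V$.

Call a cube $Q$ \textit{good} for a packing $X$ if $X$ is $(R,\eta)$-regular at its center and $Q$ is not in the first slab of cubes. In that case the adjacent cube $Q^-=Q-(L,0,\dots,0)$ comes before $Q$. By Lemma \ref{lem:stable}(a) with radius $R+1$, at most $C_L\delta n+o(n)$ cubes are bad.

For a good cube, let $\Gamma_Q$ be the total gap of the $\eta$-bonds inside $Q$, and $\Gamma_Q^+$ the total gap of those within $R/2$ of its center. Let $t_Q$ be the least positive multiple of $\delta/L$ with
\[ \Gamma_Q+\Gamma_Q^+/L\le t_Q\,\tau m/2\,. \]
Each bond contributes to at most one $\Gamma_Q$ and to at most $C$ of the $\Gamma_Q^+$. So Lemma \ref{lem:stable}(b) gives
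\begin{equation}
\label{eq:budget}
\sum_{Q\text{ good}}t_Q\le(1+C/L)\,k\delta\,.
\end{equation}
Also $t_Q\le C\eta+\delta$, so we may assume $t_Q\le L^{-2d-14}$.

The \textit{type} of $X$ records which cubes are good, the number $n_Q$ of centers in each cube, and the numbers $t_Q$. By \eqref{eq:budget} there are at most $L^{Ck}$ types. Fix a type, a cube $Q$, and the configuration $Y$ in all earlier cubes. We bound the volume of the set of unordered configurations in $Q$ that occur in some completion $X$ of $Y$ of this type. For a bad cube, the volume is at most $L^{dn_Q}/n_Q!\le e^{L^d}$. For a good cube, we claim that it is at most
\begin{equation}
\label{eq:cube}
t_Q^{\,dn_Q}\exp\big(mb_L+CL^{d-1}\big)\,.
\end{equation}

Write $t=t_Q$. By Lemma \ref{lem:fit}, each completion $X$ is $(R/4,L^{d+4}t)$-regular at the center of $Q$, with respect to some close packing $\Lam_X$. This ball contains $Q\cup Q^-$. Fix $d+1$ points of $Y$, within bounded distance of the center of $Q^-$, spanning a simplex of volume bounded below. Mark the corresponding points of $\Lam_X$.

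Up to isometry, the part of $\Lam_X$ within $R$ of the first marked point, together with the marking, has at most $e^{CL}$ possible forms. If two completions give the same form, the isometry between them moves the marked points by at most $2L^{d+4}t$. It therefore moves points near $Q$ by at most $CL^{d+5}t$. Choosing one representative of each form gives a list of at most $e^{CL}$ close packings, which depends only on $Y$ and the type.

For every completion there is now a $\Lam$ in this list with
\[ X\cap Q=\{x+tu(x):x\in S\},\qquad|u(x)|\le L^{d+6},\qquad|S|=n_Q, \]
where $S$ is as in Definition \ref{def:K}. There are at most $e^{CL^{d-1}}$ choices of $S$. By \eqref{eq:linear}, an edge $e\subset Q[1]$ corresponding to a bond with gap $\gamma$ satisfies
\[ -1/L\le D_eu\le\gamma/t\,. \]
Let $z$ be the center of $Q$. Adding $(x-z)/L$ to $u(x)$ increases every strain by $1/L$, and produces a point of $K(\Lam,Q,S)$. This proves \eqref{eq:cube}.

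Now multiply these bounds over the cubes in order, and sum over types. Since $km=(1+O(\delta))n$, we obtain
\[ \log Z(n,V)\le nb_L+\frac{Cn}L+C_L\delta n+o(n)+\max_{\text{types}}\ d\sum_{Q\text{ good}}n_Q\log t_Q\,. \]
A good cube has $n_Q\le(1+C/L)m$, and the good cubes contain all but $C_L\delta n+o(n)$ of the centers. Using $\log(t_Q/\delta)\le t_Q/\delta-1$ and \eqref{eq:budget},
\[ \sum_{Q\text{ good}}n_Q\log t_Q\le n\log\delta+\frac{Cn}L+C_Ln\,\delta\log(1/\delta)+o(n)\,. \]
Divide by $n$, and let $n\to\infty$ and $\delta\to0$.
\end{proof}

\section{The limiting polytope}
\label{sec:polytope}

The polytope $K$ has a free boundary, so its configurations cannot be placed side by side to form a packing. In this section we compare it with polytopes whose configurations can. Comparisons of this kind are familiar for convex gradient models; see for example \cite{fs}.

Let $\ell$ be a large integer. For $d\ne3$, a \textit{block} is the set of points of $\Lam$ whose coordinates in a fixed basis lie in $\{0,\dots,\ell-1\}$, or an image of this set under a symmetry of $\Lam$. For $d=3$, take the layers to be horizontal. A block then consists of the points of $\ell$ consecutive layers lying over a half-open rhombus with sides of length $\ell$ in lattice directions.

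A block $T$ has $\ell^d$ points. Its \textit{interior} $T^\circ$ consists of the points all of whose neighbors are in $T$, and $|T\setminus T^\circ|\le C\ell^{d-1}$.

\begin{defn}
Given clearances $a_e\ge0$ on the edges of $T$, the free volume $\Phi_T(a)$ is the volume of the set of $w:T^\circ\to\R^d$, extended by zero, such that $a_e+D_ew\ge0$ for every edge $e$ meeting $T^\circ$.
\end{defn}

This set is bounded, because $\sum_eD_ew=0$ and, by Lemma \ref{lem:rigid}, the strains determine $w$. The function $\Phi_T$ is increasing and homogeneous of degree $d|T^\circ|$. By the Brunn--Minkowski inequality it is log-concave.

We call $a$ \textit{crystalline at level $t$} in the following cases. For $d\ne3$, we require $a_e=t$ for all $e$. For $d=3$, we require that $a$ take one value $a_0$ on all horizontal edges, and one value $a_j$ on all edges between the $j$th and $(j+1)$st layers, where
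\[ \frac12\Big(a_0+\frac1\ell\sum_{j=1}^{\ell-1}a_j\Big)\le t\,. \]

\begin{lemma}
\label{lem:tile}
If $a$ is crystalline at level $t$, then
\[ \ell^{-d}\log\Phi_T(a)\le\sigma+d(t-1)+C\ell^{-1}\log\ell\,. \]
\end{lemma}

\begin{proof}
By homogeneity and $\log t\le t-1$, it suffices to treat $t=1$. Tile a close packing periodically by translates of $T$. For $d=3$, stack the slabs so that adjacent layers are in close-packed position, and give the edges between slabs clearance $a_\ell=0$.

There is a displacement $u_0$ with strains $a$ that increases volume at rate at most $d$. For $d\ne3$, take $u_0(x)=x$. For $d=3$, stretch horizontally at rate $a_0$, and stretch the $j$th layer spacing at rate $(3a_j-a_0)/2$. An edge crossing that spacing has strain $\frac13a_0+\frac23\cdot\frac12(3a_j-a_0)=a_j$. Volume grows at rate $\frac32(a_0+\ell^{-1}\sum_{j\ge1}a_j)\le3$.

Put $u(x)=u_0(x)+x/\ell+w(x)$. On the interior of each block, let $w$ be any point of the set defining $\Phi_T(a)$. At every other site, let $|w(x)|\le1/(2\ell)$. Then all strains of $u$ are nonnegative. By \eqref{eq:linear}, the points $x+\eps u(x)$ form a packing for all small $\eps$.

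With $\eps=\delta/(1+2/\ell)$ and $\delta$ small, this packing uses volume less than $v_*(1+\delta)^d$ per sphere. Integrating over $w$ gives
\[ s(v)\ge d\log\eps+\ell^{-d}\log\Phi_T(a)-C\ell^{-1}\log\ell\,. \]
Let $\delta\to0$.
\end{proof}

Now fix $K=K(\Lam,Q,S)$, and put $\ell=\lceil\log^2L\rceil$ and $Q'=Q[L^{2/3}]$. Let $\bar u$ be the centroid of $K$, and set $a_e=D_e\bar u\ge0$ for $e\subset Q[1]$. All error terms below are uniform as $L\to\infty$. The next lemma is our comparison with the average environment.

\begin{lemma}
\label{lem:average}
For any tiling of $\Lam$ by blocks,
\[ \log\vol K\le\sum_{T\subset Q'}\log\Phi_T(a)+o(m)\,, \]
where the sum is over the blocks of the tiling contained in $Q'$.
\end{lemma}

\begin{proof}
Let $W$ be the set of sites of $S$ outside the interiors of these blocks. Then $|W|\le Cm(\ell^{-1}+L^{-1/3})$. Let $U$ be uniform in $K$, and let $K_b$ be the section of $K$ on which $u|_W=b$. Reveal $U|_W$ first. The chain rule for differential entropy gives
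\[ \log\vol K\le d|W|\log(2L^{d+7})+\E\log\vol K_{U|_W}\,. \]
The first term is $o(m)$. By the Brunn--Minkowski and Jensen inequalities, the second is at most $\log\vol K_{\bar u|_W}$. After subtracting $\bar u$, this section lies in the product of the sets defining the $\Phi_T(a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:polytope} for $d\ne3$]
Let $G$ be the symmetry group of $\Lam$, including translations, and let $h$ be the order of its point group. The group $G$ is transitive on edges, and the stabilizer of an edge has order $2h/\tau$.

Fix a block $T$ and the tiling by its translates. Average Lemma \ref{lem:average} over the images of this tiling under the $h\ell^d$ elements of $G$ modulo its periods:
\[ \log\vol K\le\frac1{h\ell^d}\sum_{g\in G:\ gT\subset Q'}\log\Phi_T(a\circ g)+o(m)\,. \]
The sum has $N=(1+o(1))hm$ terms. For each edge $e$ of $T$, the average of $a_{ge}$ over these terms is at most
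\[ \frac{2h}{\tau N}\sum_{e'\subset Q[1]}a_{e'}\le1+o(1)\,. \]
By log-concavity and monotonicity, we may replace every $a\circ g$ by a constant clearance $1+o(1)$. Lemma \ref{lem:tile} then gives $\log\vol K\le(\sigma+o(1))m$.
\end{proof}

For $d=3$ we can average only within layers. The averaged environment could then be a bent plate, whose horizontal strain varies from layer to layer. We rule this out with Korn's inequality.

\begin{proof}[Proof of Proposition \ref{prop:polytope} for $d=3$]
Choose a smooth $\theta:\R^3\to[0,1]$ that equals $1$ on $Q'$ and is supported in $Q[L^{2/3}/2]$, with first derivatives $O(L^{-2/3})$ and second derivatives $O(L^{-4/3})$. Let $\Lam_j$ be the layers, and let $z_1,z_2,z_3$ be unit vectors in the three horizontal lattice directions. Put
\[ A_j=\sum_{i=1}^3\sum_{x\in\Lam_j}\theta(x)\,a_{\{x,x+z_i\}}\,, \]
and let $A_j'$ be the sum of $a_e$ over the edges in $Q[1]$ between $\Lam_j$ and $\Lam_{j+1}$. Then $\sum_j(A_j+A_j')\le(6+o(1))m$. We will prove the estimate
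\begin{equation}
\label{eq:flat}
\sum_j|A_{j+1}-A_j|\le CL^{8/3}\,.
\end{equation}

First we finish the proof assuming \eqref{eq:flat}. Let $G$ be generated by the horizontal translations of $\Lam$ and a rotation through $2\pi/3$ about a vertical axis through a site. It acts simply transitively on the edges within any one layer, and on the edges between any two consecutive layers.

Fix a block $T_i$ in layers $i,\dots,i+\ell-1$ for each $i$. Let $N_i$ be the number of $g\in G$ with $gT_i\subset Q'$, so that $\sum_iN_i=(3+o(1))m$. Average Lemma \ref{lem:average} over the $3\ell^3$ tilings obtained by choosing a vertical offset and an element of $G$ modulo the horizontal periods:
\[ \log\vol K\le\frac1{3\ell^3}\sum_i\ \sum_{g\in G:\ gT_i\subset Q'}\log\Phi_{T_i}(a\circ g)+o(m)\,. \]
For $N_i>0$, the average of $a_{ge}$ in the inner sum is at most $A_j/N_i$ if $e$ lies in $\Lam_j$. It is at most $A_j'/N_i$ if $e$ joins $\Lam_j$ to $\Lam_{j+1}$. So the averaged clearances are dominated by crystalline ones at level
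\[ t_i=\frac1{2N_i}\Big(\max_{i\le j<i+\ell}A_j+\frac1\ell\sum_{i\le j<i+\ell}A_j'\Big)\,. \]
By \eqref{eq:flat}, we have $\sum_iN_it_i\le\frac12\sum_j(A_j+A_j')+C\ell L^{8/3}\le(3+o(1))m$. Log-concavity, monotonicity and Lemma \ref{lem:tile} now give
\[ \log\vol K\le\frac13\sum_iN_i\big(\sigma+3(t_i-1)+o(1)\big)+o(m)\le(\sigma+o(1))m\,. \]

It remains to prove \eqref{eq:flat}. For each site $x\in Q[R_0+1]$, let $r_x$ be the infinitesimal motion that Lemma \ref{lem:rigid} fits to $\bar u$ near $x$. Join these into a smooth field $U$, using a partition of unity with bounded gradients subordinate to the balls $B(x,2)$. Motions at nearby sites differ by at most $C$ times the sum of the nearby clearances. Hence both $U-r_x$ and the symmetrized gradient of $U$ obey this bound near $x$.

The $L^1$ Korn--Poincar\'e inequality \cite{kohn} states that, on a cube of side at most $L$, the $L^1$ distance from a field to the infinitesimal motions is at most $CL$ times the $L^1$ norm of its symmetrized gradient. Subtracting an infinitesimal motion from $\bar u$ changes no strain, so we may assume
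\begin{equation}
\label{eq:korn}
\sum_{x\in\Lam\cap Q[L^{2/3}/4]}|\bar u(x)|\le CL\sum_{e\subset Q[1]}a_e\le CL^4\,.
\end{equation}

For $z\in\{z_1,z_2,z_3\}$, write $\Delta\bar u(x)=\bar u(x+z)-\bar u(x)$ and $H_j(z)=\sum_{x\in\Lam_j}\theta(x)\Delta\bar u(x)$. Then $A_j=\sum_i\langle H_j(z_i),z_i\rangle$. Let $y$ be one of the three vectors from a point of $\Lam_j$ to its neighbors in $\Lam_{j+1}$. Since $\Lam_{j+1}=\Lam_j+y$,
\begin{align*}
\langle H_{j+1}(z)-H_j(z),y\rangle&=\sum_{x\in\Lam_j}\theta(x)\big(a_{\{x+z,x+z+y\}}-a_{\{x,x+y\}}\big)\\
&\qquad+\sum_{x\in\Lam_j}\big(\theta(x+y)-\theta(x)\big)\langle\Delta\bar u(x+y),y\rangle\,.
\end{align*}
Sum by parts in the direction $z$. In absolute value, the first term is at most $CL^{-2/3}A_j'$. The second is at most $CL^{-4/3}$ times the part of the sum \eqref{eq:korn} in layer $j+1$. The three vectors $y$ form a basis of fixed shape, so the same bounds control $|H_{j+1}(z)-H_j(z)|$. Summing over $j$ gives $C(L^{7/3}+L^{8/3})$, and thus \eqref{eq:flat}.
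\end{proof}

\section{Conclusions and conjectures}
\label{sec:conjectures}

The proof also identifies the constant. For $d=2,8,24$, it shows that $\sigma_d$ is the limit of $\ell^{-d}\log\Phi_T(1)$, the free volume per sphere of a block with a clamped boundary. For $d=3$, one must first maximize over stackings and over crystalline clearances at level $1$. Numerical work \cite{krs} favors the face-centered cubic stacking, which suggests the following form of a long-standing belief.

\begin{conj}
The constant $\sigma_3$ is the limit of $\ell^{-3}\log\Phi_T(1)$ for blocks of the face-centered cubic lattice.
\end{conj}

Theorem \ref{thm:main} does not establish long-range order or a phase transition. It also says nothing about the remaining dimensions, where we have no analogue of Lemma \ref{lem:stable}. There the densest packings might contain a positive fraction of spheres that are free to rattle, which would lower the coefficient $d$. We expect the order of the divergence to be universal.

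\begin{conj}
In every dimension $d$ there are $c_1,c_2>0$ such that, for $\alpha$ close to $\alpha_*$,
\[ \frac{c_1}{1-\alpha/\alpha_*}\le p(v)\,v\le\frac{c_2}{1-\alpha/\alpha_*}\,. \]
\end{conj}

\end{document}
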